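\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}{Definition}
\def\ZZ{{\mathbb Z}}
\def\RR{{\mathbb R}}
\def\CC{{\mathbb C}}
\def\TT{{\mathbb T}}
\def\Sp{{\mathbb S}}
\def\CP{{\mathbb C\mathbb P}}
\def\CPb{\overline{\mathbb C\mathbb P}_2}
\def\ve{\varepsilon}
\begin{document}

\title{On the Topology of Scalar-Flat\\ Anti-Self-Dual $4$-Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to homotopy equivalence, which compact oriented $4$-manifolds with torsion-free fundamental group admit scalar-flat anti-self-dual metrics, and show that every compact scalar-flat anti-self-dual manifold is finitely covered by one of these. This extends the simply connected classification of LeBrun and Maskit. The two main ingredients are a proof that the fundamental group is virtually free unless the metric is locally K\"ahler, and a construction of such metrics on the one-point blow-ups of $S^1\times S^3$ and of $S^2$-bundles over the torus and the Klein bottle.
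\end{abstract}

\section{Introduction}

A metric on a compact $4$-manifold is called \emph{optimal} if no other metric has a curvature tensor of smaller $L^2$ norm. The question of which manifolds carry such metrics goes back to Thom and Berger; see \cite{L04}. Einstein metrics are optimal, and so are the metrics of the following class.

\begin{defn}
A metric on an oriented $4$-manifold is \emph{anti-self-dual} (ASD) if its self-dual Weyl curvature $W_+$ vanishes. It is \emph{scalar-flat anti-self-dual} (SFASD) if its scalar curvature $s$ vanishes as well.
\end{defn}

LeBrun and Maskit \cite{LM} found all the homeomorphism types of simply connected compact SFASD manifolds. Our aim is to remove the hypothesis of simple connectivity.

\subsection{Obstructions and Examples}

There are two classical sources of obstructions. The first is Lafontaine's observation \cite{laf} that a compact SFASD manifold satisfies
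\begin{equation}\label{lafo}
(2\chi+3\tau)(M)=-\frac1{8\pi^2}\int_M|\mathring r|^2d\mu\le 0,
\end{equation}
with equality only if $\Lambda^+$ is flat. The second, exploited by LeBrun \cite{L86}, is the Weitzenb\"ock formula for self-dual $2$-forms,
\begin{equation}\label{weitz}
\Delta=2d^+d^*=\nabla^*\nabla+2\Big(\frac s6-W_+\Big).
\end{equation}
It shows that a compact SFASD manifold with $b_+\ne0$ is K\"ahler. In the simply connected case these leave only $K3$, the manifolds $\CP_2\#k\CPb$ with $k\ge10$, and manifolds homeomorphic to $k\CPb$ with $k\ge5$. All of these types occur, by the work of Yau, of Rollin and Singer \cite{RS}, and of LeBrun and Maskit \cite{L04,LM}.

Much less has been known about other fundamental groups. For ASD manifolds with $s>0$, Reznikov \cite{rez} asked which groups occur, and showed that $b_1>0$ whenever $\pi_1$ has a non-trivial unitary representation. Non-simply connected SFASD examples include the blown-up ruled surfaces of \cite{L91b,KLP,RS} and the circle-invariant metrics of Kim \cite{kim}. Over an elliptic curve, the construction of \cite{RS} requires at least two blow-ups, whereas \eqref{lafo} only demands one.

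\subsection{The Main Results}

For $m,k\ge0$, set
$$H_{m,k}=m(S^1\times S^3)\#k\CPb .$$
By a \emph{sphere bundle} we mean the oriented total space $E$ of an $S^2$-bundle over a closed surface $S$, which need not be orientable. The values of $2\chi+3\tau$ on $H_{m,k}$ and on $E\#k\CPb$ are $4-4m-k$ and $4\chi(S)-k$.

\begin{main}\label{A}
Let $M$ be a smooth compact connected oriented $4$-manifold which admits an SFASD metric. Then some finite cover of $M$ has torsion-free fundamental group. If $\pi_1(M)$ is itself torsion-free, then
\begin{itemize}
\item[\rm(i)] $M$ is diffeomorphic to $K3$ or to a flat manifold; or
\item[\rm(ii)] $M$ is diffeomorphic to $E\#k\CPb$, where $E$ is a sphere bundle over a surface $S\ne\RR\mathbb P^2$ and $k>4\chi(S)$; or
\item[\rm(iii)] $M$ is topologically $s$-cobordant to $H_{m,k}$, where $4m+k\ge5$.
\end{itemize}
In case {\rm(iii)}, $M$ is homotopy equivalent to $H_{m,k}$, and is homeomorphic to it if $m\le1$.
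\end{main}

Nothing can be removed from this list.

\begin{main}\label{B}
Besides $K3$ and the flat manifolds, the following all admit SFASD, and hence optimal, metrics:
\begin{itemize}
\item $E\#k\CPb$, for every sphere bundle $E$ over a surface $S\neq\RR\mathbb P^2$ and every $k\ge0$ with $k>4\chi(S)$;
\item $H_{m,k}$, for all $m,k\ge 0$ with $4m+k\ge5$.
\end{itemize}
\end{main}

\begin{cor}
A compact oriented $4$-manifold with torsion-free fundamental group is orientedly homotopy equivalent to an SFASD manifold if and only if it is orientedly homotopy equivalent to one of the manifolds of Theorem~\ref{B}.
\end{cor}

The simply connected cases of Theorems \ref{A} and \ref{B} are the classification of \cite{LM}, whose existence results we use. The cases of Theorem \ref{B} that require a new construction are $H_{1,1}$ and the one-point blow-ups of sphere bundles over the torus and the Klein bottle. Like $5\CPb$, they have $2\chi+3\tau=-1$.

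The main step in Theorem \ref{A} holds under a weaker curvature hypothesis, the non-negative version of the half-PIC condition of Richard and Seshadri \cite{RiS}.

\begin{main}\label{C}
Let $(M,g)$ be a compact connected oriented $4$-manifold with $\frac s6-W_+\ge0$, whose universal cover carries no non-zero parallel self-dual $2$-form. Then $\pi_1(M)$ is virtually free, and every finite cover of $M$ with torsion-free fundamental group is topologically $s$-cobordant to some $H_{m,k}$.
\end{main}

In particular, every compact ASD manifold with $s>0$ has virtually free fundamental group. Under the stronger hypothesis of positive isotropic curvature, this conclusion is known by Ricci flow methods \cite{CTZ}.

Two things are not achieved here. In case (iii) we do not determine the diffeomorphism type, which remains open even for $m=0$, nor the homeomorphism type when $m\ge2$. And manifolds whose fundamental group has torsion are classified only up to finite covers.

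\subsection{Strategy of the Proof}

In \S\ref{group} we use \eqref{weitz} to invert $\Delta$ on integrable self-dual forms on the universal cover. This produces an $L^1$-valued cocycle of linear growth, which no one-ended group can carry. In \S\ref{top} we apply Donaldson's theorem to finite covers in order to identify the equivariant intersection form.

For the new examples we start, in \S\ref{crease}, from two conformally flat copies of $T^2\times D^2$, joined along a crease. In \S\ref{glue} we blow up a fine lattice of points on the crease, at exactly the scale for which the Burns metrics absorb its distributional curvature, and perturb to an ASD metric. The blown-up points form one orbit of a free action of a finite group, so the quotient has been blown up only once. The use of many small copies of $\CPb$ to cancel $W_+$ is due to Taubes \cite{tau}; for the general gluing framework, see \cite{flo,KS}.

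Let $\lambda(g)$ denote the lowest eigenvalue of $6\Delta+s$. Its sign is conformally invariant, and $\lambda(g)=0$ exactly when $g$ is conformal to a scalar-flat metric. On $H_{1,1}$ we make $\lambda$ change sign, as in \cite{kim,L04,LM}. On ruled surfaces it cannot be positive, and we use an index argument to show that it vanishes. This is done in \S\ref{flat}.

\section{The Fundamental Group}\label{group}

In this section $(M,g)$ satisfies the hypotheses of Theorem \ref{C}, $\tilde M$ is its universal cover, and $\Gamma=\pi_1(M)$.

\subsection{An $L^1$ Estimate}

\begin{lem}\label{green}
For each smooth compactly supported self-dual form $\eta$ on $\tilde M$, there is a smooth self-dual form $\phi$ with $\Delta\phi=\eta$ and $\nabla^j\phi\in L^1\cap L^\infty$ for $j\le2$.
\end{lem}

\begin{proof}
By \eqref{weitz}, a solution $\phi_t$ of the heat equation on $\Lambda^+$ satisfies
\begin{equation}\label{sub}
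(\partial_t+\Delta)|\phi_t|^2\le-2|\nabla\phi_t|^2 ,
\end{equation}
so $e^{-t\Delta}$ has norm at most $1$ on $L^\infty$. We claim that $e^{-\Delta}$ has norm less than $1$.

If not, there are forms $\phi^i$ with $|\phi^i|\le1$ and points $x_i$ with $|e^{-\Delta}\phi^i|(x_i)\to1$. After applying deck transformations, we may assume that $x_i\to x$. By interior estimates, a subsequence of $e^{-t\Delta}\phi^i$ converges on $\tilde M\times(0,\infty)$ to a solution with $|\phi_t|\le1$ and $|\phi_1|(x)=1$. The strong maximum principle gives $|\phi_t|\equiv1$ for $t\le1$. Then $\phi_1$ is parallel by \eqref{sub}, contrary to hypothesis.

The norm of $e^{-t\Delta}$ on $L^\infty$ therefore decays exponentially. Since the heat kernel is symmetric, so does its norm on $L^1$. Hence $\phi=\int_0^\infty e^{-t\Delta}\eta\,dt$ lies in $L^1\cap L^\infty$ and solves $\Delta\phi=\eta$. Interior elliptic estimates on unit balls give the statement about derivatives.
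\end{proof}

Recall that a \emph{cocycle} is a map $b$ from a group to one of its modules such that $b(\gamma\gamma')=b(\gamma)+\gamma b(\gamma')$. We write $|\gamma|$ for word length.

\begin{lem}\label{cocycle}
There is a cocycle $b:\Gamma\to L^1(\tilde M,\Lambda^1)$ with $\|b(\gamma)\|_{L^1}\ge c|\gamma|-C$, for some constants $c,C>0$.
\end{lem}

\begin{proof}
Fix a smooth compactly supported function $\nu\ge0$ of integral $1$. For $\gamma\in\Gamma$, choose a smooth compactly supported $1$-form $a$ with $d^*a=\gamma\nu-\nu$. Let $\phi$ be given by Lemma \ref{green} for $\eta=d^+a$, and set
$$b(\gamma)=a-2d^*\phi .$$
This form and its first derivatives lie in $L^1\cap L^\infty$, and $d^+b(\gamma)=0$. Stokes' theorem gives $\int db(\gamma)\wedge db(\gamma)=0$, so $b(\gamma)$ is closed. Moreover, since $\phi$ and $\nabla\phi$ are integrable,
\begin{equation}\label{char}
\int\langle b(\gamma),du\rangle\,d\mu=\int u\,(\gamma\nu-\nu)\,d\mu
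\end{equation}
for every smooth function $u$ with bounded gradient.

There is only one smooth closed form in $L^1\cap L^\infty$ satisfying \eqref{char}, because the difference of two is of the form $du$ and is orthogonal to itself. The cocycle identity follows. Finally, take $u$ to be a smoothing of the distance from a base point $o$, with $|du|\le2$. Then \eqref{char} gives $2\|b(\gamma)\|_{L^1}\ge \operatorname{dist}(o,\gamma o)-C$.
\end{proof}

\subsection{Cocycles and Ends}

The next lemma is a vector-valued form of the known fact that reduced $\ell^1$-cohomology in degree one only detects ends; see \cite[Appendix A]{gou}.

\begin{lem}\label{ends}
Let $H$ be a finitely generated one-ended group and $B$ a Banach space. Every cocycle $b:H\to\ell^1(H,B)$ for the left regular action satisfies $\|b(h)\|=o(|h|)$.
\end{lem}

\begin{proof}
Define $v:H\to B$ by $v(x)=-b(x)(x)$. The cocycle identity gives $b(h)(x)=v(h^{-1}x)-v(x)$. Thus the increments of $v$ along the edges of a Cayley graph are absolutely summable. The complement of any finite set has a connected component containing all but finitely many vertices, and any two of its vertices are joined in it by a simple path. So $v$ has a limit at infinity, which we may take to be $0$.

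Let $r_\delta$ be the radial retraction of $B$ onto the ball of radius $\delta$; it is $2$-Lipschitz. The function $v-r_\delta\circ v$ has finite support, and so defines a bounded cocycle. By dominated convergence, the sum $\theta_\delta$ of the norms of the increments of $r_\delta\circ v$ tends to $0$ with $\delta$. Since $\|b(h)\|\le C_\delta+\theta_\delta|h|$, the lemma follows.
\end{proof}

\begin{prop}\label{vfree}
The group $\Gamma$ is virtually free.
\end{prop}

\begin{proof}
By Dunwoody's accessibility theorem \cite{dun}, $\Gamma$ is the fundamental group of a finite graph of groups whose edge groups are finite and whose vertex groups are finitely generated, with at most one end. Because the edge groups are finite, each vertex group $H$ is quasi-isometrically embedded in $\Gamma$. As an $H$-module, $L^1(\tilde M,\Lambda^1)$ is $\ell^1(H,B)$, where $B$ is the space of integrable $1$-forms on a fundamental domain for $H$. Lemmas \ref{cocycle} and \ref{ends} therefore show that $H$ is not one-ended. So all vertex groups are finite, and $\Gamma$ is virtually free.
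\end{proof}

\section{The Underlying Manifold}\label{top}

\subsection{Definite Forms over Free Groups}

Donaldson's theorem was applied to finite covers, in order to constrain equivariant intersection forms, by Friedl, Hambleton, Melvin and Teichner \cite{FHMT}. For the case $m=1$ of the next result, see Kawauchi \cite{kaw}.

\begin{prop}\label{definite}
Let $M$ be a smooth compact oriented $4$-manifold with $b_+=0$, whose fundamental group $\Gamma$ is free of rank $m$. Then $M$ is topologically $s$-cobordant to $H_{m,k}$, where $k=b_2(M)$.
\end{prop}

\begin{proof}
Since $\Gamma$ is free, $\Pi=\pi_2(M)$ is a finitely generated stably free $\ZZ\Gamma$-module, and its equivariant intersection form is non-singular \cite{HKT}. By \cite{bass}, $\Pi$ is free. Fix a basis, and let $A$ be the matrix of minus the form; both $A$ and $A^{-1}$ have entries in $\ZZ\Gamma$. Let $R\ge 1$ bound the lengths of the group elements that occur in $A$. Let $\langle\,,\rangle$ be minus the integer-valued intersection form on $\Pi=H_2(\tilde M)$.

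Consider a normal subgroup $K$ of finite index, and the corresponding cover $M_K$. As $K$ is free, $H_2(M_K)$ is the module of coinvariants $\Pi_K$, and minus its intersection form is given by the reduction $A_K$ of $A$. The quantities $\chi$, $\tau$ and $1-b_1$ are all multiplied by the degree of the cover, so $b_+(M_K)=0$. By Donaldson's theorem \cite{don}, $\Pi_K$ is thus positive definite and is spanned by vectors of norm $1$.

Let $x$ be such a vector. The $\ell^2$ operator norm of $A_K^{-1}$ is bounded by a constant $C$ independent of $K$. Hence the sum of the squares of the integer coordinates of $x$ is at most $C$, and the support of $x$ in $\Gamma/K$ has at most $C$ elements. This support cannot be divided into two parts at distance greater than $R$, since $x$ would then be an orthogonal sum of two non-zero lattice vectors. Its diameter is therefore at most $CR$. Call $K$ \emph{deep} if it has no non-trivial element of length $\le10CR$. For deep $K$, it follows that $x$ lifts to a vector of norm $1$ in $\Pi$.

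Since $\Gamma$ is residually finite, any non-zero element of $\Pi$ has, for some deep $K$, a non-zero image in $\Pi_K$ of the same norm. So $\langle\,,\rangle$ is positive definite. Its vectors of norm $1$ are then mutually orthogonal up to sign, and span a $\Gamma$-invariant orthogonal summand $\Pi'$. For deep $K$ the map $\Pi'\to\Pi_K$ is onto, so the complementary summand maps to zero in $\Pi_K$. That summand therefore vanishes, and $\Pi'=\Pi$.

Elements of $\Pi$ have finite support and $\Gamma$ is torsion-free, so $\Gamma$ acts freely on the pairs $\pm x$ of vectors of norm $1$. A set of orbit representatives is an orthonormal $\ZZ\Gamma$-basis. Thus $M$ and $H_{m,k}$ have isometric equivariant intersection forms.

Both manifolds have vanishing Kirby--Siebenmann invariant. Both are spin if $k=0$, and both have non-spin universal cover if $k>0$. Free groups are geometrically $2$-dimensional and satisfy the Farrell--Jones conjectures. For such groups, Hambleton, Kreck and Teichner \cite[Theorem C]{HKT} show that the equivariant form, the $w_2$-type and the Kirby--Siebenmann invariant determine the $s$-cobordism class.
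\end{proof}

\subsection{Proofs of Theorems \ref{A} and \ref{C}}

Under the hypotheses of Theorem \ref{C}, formula \eqref{weitz} shows that every finite cover of $M$ has $b_+=0$. A torsion-free virtually free group is free. So Theorem \ref{C} follows from Propositions \ref{vfree} and \ref{definite}.

Now let $(M,g)$ be SFASD, and let $d$ be the dimension of the space of parallel self-dual forms on $\tilde M$.

If $d=0$, Theorem \ref{C} applies and the inequality \eqref{lafo} is strict. This gives (iii). When $m\le1$, the $s$-cobordism is a topological product \cite{FQ}.

If $d\ge2$, then $\tilde M$ is hyper-K\"ahler, so $M$ is flat or is covered by $K3$ \cite{hit74}. This gives (i).

If $d=1$, then $M$ or a double cover $M'$ is scalar-flat K\"ahler and not Ricci-flat. By Yau's vanishing theorem \cite{yau} and \eqref{lafo}, this complex surface is a blow-up of a geometrically ruled surface, and has $c_1^2<0$. Its fundamental group is torsion-free, and if it is $M$ itself we have (ii).

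Otherwise $M=M'/\iota$ for a free anti-holomorphic involution $\iota$. Assume that $\pi_1(M)$ is torsion-free. Then $M'$ is not simply connected, so its ruling is the Albanese map, and $\iota$ induces an involution of the base. This involution is free, because an invariant fiber, being simply connected, would give an element of order $2$ in $\pi_1(M)$. We can therefore contract $(-1)$-curves in conjugate pairs until all fibers are smooth. This exhibits $M$ as $E\#k\CPb$, and (ii) follows from \eqref{lafo}. Theorem \ref{A} is proved.

\section{Conformally Flat Metrics with a Crease}\label{crease}

\subsection{Solid Tori}

Let $G(t)=G_0+tG_1$ be an affine path of quadratic forms on $\RR^3$, with $G_0>0$. Let $\mu_1\ge\mu_2\ge\mu_3$ be the eigenvalues of $G_1$ relative to $G_0$. On the interval where $G>0$, set
\begin{equation}\label{model}
g=\frac{dt^2}{P(t)}+G(t),\qquad P=\frac{\det G}{\det G_0}.
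\end{equation}

\begin{lem}\label{solid}
The metric \eqref{model} is conformally flat, and $s=-\frac34P''$. Suppose that $\mu_1$ is positive and simple, with unit eigenvector $u$. Then, after dividing by the translation
$$e=\frac{4\pi\,u}{\sqrt{(\mu_1-\mu_2)(\mu_1-\mu_3)}}$$
and collapsing the resulting circles at $t=-1/\mu_1$, the metric extends smoothly.
\end{lem}

\begin{proof}
Take $G_0=I$ and $G_1$ diagonal. The substitution $t'=t/(1+\mu_2t)$ turns $(1+\mu_2t)^{-1}g$ into the metric \eqref{model} with eigenvalues $\mu_j-\mu_2$. That metric is the product of a line with a space of constant curvature $(\mu_1-\mu_2)(\mu_2-\mu_3)/4$. The formula for $s$ is a direct computation. For the last claim, put $Q=(\mu_1-\mu_2)(\mu_1-\mu_3)$ and $y^2=4(1+\mu_1t)/Q$. Then $G_{11}=Qy^2/4$ and $dt^2/P=(1+O(y^2))dy^2$, and all coefficients are smooth in $y^2$.
\end{proof}

We call $\pm e$ the \emph{closing vector}. It depends smoothly on $(G_0,G_1)$, and is equivariant under $GL(3,\RR)$.

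\subsection{Creased Metrics}

Now let $\alpha$ be a non-zero linear form on $\RR^3$, and consider
$$G(t)=G_0+tG_1-|t|\,\alpha^2 .$$
We call $p=(G_0,G_1,\alpha^2)$ \emph{admissible} if the largest eigenvalue of each of $\alpha^2\pm G_1$ is positive and simple. Then $G>0$ on an interval $(t_-,t_+)$, and \eqref{model} has closing vectors $e_-$ and $e_+$ at its two ends. We define
\begin{equation}\label{lamp}
\lambda(p)=\inf_u\ \frac{\int_{t_-}^{t_+}\big(6P\,u'^2-\frac34P''u^2\big)\,dt}{\int_{t_-}^{t_+}u^2\,dt},
\end{equation}
where $P''$ is computed separately on the two sides of $t=0$, with \emph{no} delta term. This number is continuous in $p$, and is invariant under $GL(3,\RR)$.

Let $\TT=\RR^3/\ZZ^3$, and fix primitive vectors $v_\pm\in\ZZ^3$. Let $N$ be obtained from $[t_-,t_+]\times\TT$ by collapsing the circles in the directions $v_\pm$ at the two ends, and let $\Sigma=\{t=0\}$. We orient $N$ by $dt\wedge dx_1\wedge dx_2\wedge dx_3$. We identify the manifolds $N$ for nearby $p$ by reparametrizing $t$ away from $0$. When $e_\pm$ are close to $v_\pm$, set
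$$\xi(p)=(\xi_-,\xi_+)=(e_--v_-,\ e_+-v_+)\in\RR^6 .$$

If $\xi=0$, then \eqref{model} is smooth on $N-\Sigma$. In general we correct it as follows. Choose linear forms $\ell_\pm$ with $\ell_\pm(v_\pm)=1$, and a smooth function $\zeta_0$ equal to $0$ on $[0,\frac13]$ and to $1$ on $[\frac23,1]$. Keeping $P$ fixed, replace $G(t)$ on each side by its pull-back under $I+\zeta_0(t/t_\pm)\,\xi_\pm\otimes\ell_\pm$. This gives a $\TT$-invariant Lipschitz metric $g_p$ on $N$, smooth on each closed half. Off $\Sigma$ it satisfies
\begin{equation}\label{fj}
W_+(g_p)=\sum_{j=1}^6\xi_jf_j+O(|\xi|^2).
\end{equation}
Here $f_j$ is the derivative of $W_+$ with respect to $\xi_j$ at $0$, with $G$ held fixed. Both sides of \eqref{fj} are supported where $\frac13\le t/t_\pm\le\frac23$. We write $s_p$ for the scalar curvature of $g_p$ off $\Sigma$, a bounded function. When $\xi=0$, the ground state of $6\Delta+s_p$ on $N$ is $\TT$-invariant, so its eigenvalue is $\lambda(p)$.

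\subsection{Deformation Theory}

For a metric $g$ and a trace-free symmetric endomorphism $h$, we identify the bundles $\Lambda^+$ of $g$ and $ge^h$ by means of $e^{h/2}$. Let $D$ be the linearization of $h\mapsto W_+(ge^h)\in\Gamma(\odot^2_0\Lambda^+)$.

On flat space $DD^*=c\Delta^2$ with $c>0$. Indeed, the symbol of $DD^*$ is non-zero and $Spin(4)$-equivariant; one factor of $Spin(4)$ acts transitively on unit covectors and trivially on $\odot^2_0\Lambda^+$, while the other acts irreducibly on $\odot^2_0\Lambda^+$. In particular, $D^*$ has injective symbol. On a hypersurface $\odot_0^2\Lambda^+$ is identified with the trace-free tangential tensors. The symbol of $D$ in the normal direction then sends $h$ to a non-zero multiple of its trace-free tangential part $h^\top$.

\begin{lem}\label{coker}
Suppose that $\xi(p)=0$. If $\psi$ is a $\TT$-invariant solution of $D^*\psi=0$ on $N-\Sigma$ which is $L^2$-orthogonal to $f_1,\dots,f_6$, then $\psi=0$.
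\end{lem}

\begin{proof}
We work on one half of $N$. The trace-free tangential part of $D^*\psi=0$ is a second-order linear ODE for $\psi$, regular up to $t=0$. So $\psi$ is smooth up to $\Sigma$, and it suffices to show that $\psi$ and $\psi'$ vanish there.

Vary $(G_0,G_1)$, and let $h$ be the trace-free part of the variation of $g_p$. By \eqref{fj}, $Dh$ is a linear combination of the $f_j$. The boundary term in Green's formula for $h$ and $\psi$ therefore vanishes. Up to a non-zero factor it is
$$\langle (h^\top)',\psi\rangle-\langle h^\top,\psi'\rangle+\langle \mathsf b\,h,\psi\rangle\qquad\text{at }t=0,$$
for some linear map $\mathsf b$. Varying only $G_1$ gives $h(0)=0$ with $(h^\top)'(0)$ arbitrary, so $\psi(0)=0$. Varying $G_0$ makes $h^\top(0)$ arbitrary, so $\psi'(0)=0$.
\end{proof}

\section{The Gluing Construction}\label{glue}

Let $L_n\supset\ZZ^3$ be lattices in which $v_\pm$ are still primitive, and such that $nL_n\to\ZZ^3$. The finite subgroups $F_n=L_n/\ZZ^3$ of $\TT$ then act freely on $N$. Put $\ve=1/n$. Fix a compact set $\mathcal P$ of admissible data, and, using the maximum norm on $\RR^6$, let
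$$\mathcal P_n=\{p\in\mathcal P:\ |\xi(p)|\le\ve^{1/20}\}.$$
All constants below are independent of $n$ and of $p\in\mathcal P_n$.

Near $\Sigma$ we use the coordinate $z=\int_0^t dt/P$ and the flat metric $\bar g=dz^2+G_0$. Let $\kappa=|\alpha|^2_{G_0}$. Let $J$ be the constant, positively oriented, $\bar g$-orthogonal complex structure which takes $\partial_z$ to the unit vector dual to $\alpha/\sqrt\kappa$. Let $N_{n,p}$ be the blow-up of $N$, with respect to $J$, at the points of $F_n\subset\Sigma$. These manifolds form a smooth family in $p$, and
$$N_{n,p}/F_n\approx(N/F_n)\#\CPb .$$

\begin{prop}\label{gluing}
For large $n$ there are smooth $F_n$-invariant metrics $\hat g_{n,p}$ on $N_{n,p}$ and vectors $\eta_n(p)\in\RR^6$, depending continuously on $p\in\mathcal P_n$ (the metrics in the $C^2$ topology), such that:
\begin{itemize}
\item[\rm(a)] $|\eta_n(p)|\le C\ve^{1/10}$, and $\hat g_{n,p}$ is ASD whenever $\xi(p)+\eta_n(p)=0$;
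\item[\rm(b)] if $p_n\in\mathcal P_n$ and $p_n\to p$, then $\lambda(\hat g_{n,p_n})\to\lambda(p)$.
\end{itemize}
\end{prop}

The proof occupies the rest of this section.

\subsection{Approximate Solutions}

For a function $\Psi$, let $\mathcal H(\Psi)$ be the symmetric tensor associated with $\frac i2\partial\bar\partial\Psi$. On an interval $|z|\le2z_0$ disjoint from the supports of the $f_j$, we have
$$g_p=P\,dz^2+G=\bar g+z\,g_1+\mathcal H(\Psi_0)+g_2,\qquad \Psi_0=-\tfrac23\kappa|z|^3 .$$
Here $\mathcal H(\Psi_0)=-|z|(\kappa\,dz^2+\alpha^2)$, the tensor $g_1$ is constant, and $g_2=O(z^2)$ is smooth on each side of $\Sigma$.

Let $V$ be the $G_0$-covolume of $L_n$, and set
$$a=\frac{\kappa V}{2\pi^2}\asymp\ve^3 .$$
With this choice, there is an $L_n$-periodic solution of
$$\Delta_{\bar g}^2\Psi=-16\pi^2a\sum_{x\in L_n}\delta_{(0,x)}$$
on $\RR\times\RR^3$ whose average over $\TT$ is $\Psi_0$, and whose other Fourier modes decay as $|z|\to\infty$. Let $r$ be the distance to $\{0\}\times L_n$. Rescaling by $\ve$ shows that, for a small constant $c>0$ and all $j$,
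\begin{equation}\label{psi}
\begin{aligned}
|\partial^j\mathcal H(\Psi-a\log r^2)|&\le C_j\,\ve^{1-j}&&(r\le c\ve),\\
|\partial^j\mathcal H(\Psi-\Psi_0)|&\le C_j\,\ve^{1-j}e^{-c|z|/\ve}&&(r\ge c\ve,\ z\neq0).
\end{aligned}
\end{equation}
Let $\zeta$ be a cut-off function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Our approximate solution is
$$g_\ve=g_p-\zeta(|z|/\ve)\,g_2+\zeta(|z|/z_0)\,\mathcal H(\Psi-\Psi_0).$$
For $|z|\le\ve$ it equals $\bar g+zg_1+\mathcal H(\Psi)$, so the crease has disappeared. For $r\le c\ve$ it equals $g_B+h'$, where
$$g_B=\bar g+\mathcal H(a\log r^2)$$
is the Burns metric, and $h'$ is smooth on the Euclidean ball with $|\partial^jh'|\le C_j\ve^{1-j}$. Recall that $g_B$ is a scalar-flat K\"ahler metric on the blow-up of $\CC^2$, whose conformal compactification is the Fubini--Study metric on $\CPb$ \cite{L88}. Since $g_B\ge\bar g$, it follows that $g_\ve$ is a smooth $F_n$-invariant metric on $N_{n,p}$.

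Choose a smooth invariant function $\rho$, continuous in $p$, comparable to $\sqrt{r^2+a}$ for $|z|\le 2z_0$ and to $1$ elsewhere, with $|\nabla^j\rho|\le C_j\rho^{1-j}$. The geometry of $g_\ve$ is uniformly bounded at scale $\rho$. More precisely, for any fixed large $R$ and for large $n$,
\begin{equation}\label{close}
\begin{aligned}
\rho^j|\nabla^j(g_\ve-g_B)|&\le C_j\ve&&(r\le c\ve),\\
\rho^j|\partial^j(g_\ve-\bar g)|&\le C_j/R&&(R\sqrt a\le\rho\le1/R).
\end{aligned}
\end{equation}

\begin{lem}\label{error}
For every $j$,
$$\rho^j\big|\nabla^j\big(W_+(g_\ve)-W_+(g_p)\big)\big|+|s(g_\ve)-s_p|\le C_j(\ve/\rho)^4 .$$
\end{lem}

\begin{proof}
For a K\"ahler metric, $W_+$ is proportional to $s$. Hence the linearizations of $W_+$ and $s$ at $\bar g$ both annihilate $\mathcal H(\Phi)$ when $\Phi$ is biharmonic. They also annihilate $zg_1$.

Where $r\ge c\ve$, the remaining errors come from terms that are quadratic in the deviation from $\bar g$, and from the two cut-offs. By \eqref{psi}, they are $O(e^{-c'\rho/\ve})$, and each derivative costs a factor $C/\ve$.

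Where $r\le c\ve$, the metric $g_B$ has $W_+=s=0$, and the curvatures $W_+$ and $s$ of $\bar g+h'$ are $O(1)$. The interaction of $h'$ with $g_B-\bar g$ contributes $O(\ve\cdot a\rho^{-2}\cdot\rho^{-2})$. In the core $r\le\sqrt a$, the same bound follows directly from \eqref{close}. Here each derivative costs a factor $C/\rho$. Since $\ve a\asymp\ve^4$, the lemma follows.
\end{proof}

\subsection{The Linear Problem}

Fix $\beta=8/5$. Write $\|\cdot\|$ and $(\,,)$ for the $L^2$ norm and inner product. For $F_n$-invariant sections on $N_{n,p}$, define
$$\|h\|_{\mathcal X}^2=\sum_{j\le5}\|\rho^{j-\beta}\nabla^jh\|^2,\qquad
\|f\|_{\mathcal Y}^2=\sum_{j\le3}\|\rho^{j+2-\beta}\nabla^jf\|^2,$$
$$\|\psi\|_{\mathcal Z}^2=\sum_{j\le2}\|\rho^{j+\beta-2}\nabla^j\psi\|^2 .$$
We first treat the two model spaces.

\begin{lem}\label{models}
The estimate $\|\rho^{\beta-2}\psi\|\le C\|\rho^\beta D^*\psi\|$ holds for smooth compactly supported $\psi$ on
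\begin{itemize}
\item the flat cylinder $\RR\times(\RR^3/L)$ minus its origin, with $\rho=r$, uniformly for $L$ in a compact family of lattices;
\item the Burns manifold, with $\rho=\sqrt{r^2+a}$.
\end{itemize}
\end{lem}

\begin{proof}
It suffices to solve $Dh=f$, for smooth compactly supported $f$, with
\begin{equation}\label{solve}
\|\rho^{-\beta}h\|\le C\|\rho^{2-\beta}f\| .
\end{equation}
Indeed, the estimate then follows by taking $f=\rho^{2\beta-4}\psi$ and pairing with $\psi$.

On the cylinder, let $f_0(z)$ be the average of $f$ over the torus. Let $\mathcal G$ be the sum of the non-constant Fourier modes of the fundamental solution of $DD^*=c\Delta^2$. Set $h=D^*(\mathcal G*f)+h_0$, where $h_0(z)$ is trace-free and tangential, $Dh_0=f_0$, and $h_0(0)=h_0'(0)=0$.

We have $|\nabla^2\mathcal G|\le Cr^{-2}e^{-c'|z|}$. So the first term satisfies \eqref{solve}, by Young's inequality away from the origin, and near the origin by the Stein--Weiss inequality \cite{SW}
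$$\big\||x|^{-\beta}(|x|^{-2}*f)\big\|\le C\big\||x|^{2-\beta}f\big\|\qquad\text{on }\RR^4,\quad 0<\beta<2 .$$
As for the second term, $h_0''$ is a constant multiple of $f_0$. By Cauchy--Schwarz, $h_0$ and $h_0'$ are bounded by $C\|r^{2-\beta}f\|$ on $[-1,1]$, and $r^{-\beta}$ is locally square integrable. For $|z|\ge1$ we apply Hardy's inequality twice, which is possible because $\beta>3/2$.

For the Burns metric, rescale so that $a=1$, and use the conformal invariance of $D$ to pass to $\CPb$. If $\hat r$ is the distance from the added point $\infty$, then \eqref{solve} becomes $\|\hat r^{\beta-4}h\|\le C\|\hat r^{\beta-2}f\|$. On $\CPb$ the operator $D$ is surjective; see, for example, \cite[Theorem 4.2]{LM}. Let $h_1=D^*(DD^*)^{-1}f$. Since $\hat r^{2\beta-4}$ is an $A_2$ weight, the Calder\'on--Zygmund estimate bounds $\|\hat r^{\beta-2}\nabla^jh_1\|$, $j\le2$, by $C\|\hat r^{\beta-2}f\|$.

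Because $\beta-3>-2>\beta-4$, Hardy's inequality then gives the same bound for $\|\hat r^{\beta-3}\nabla h_1\|$, for $|h_1(\infty)|$, and locally for $\|\hat r^{\beta-4}(h_1-h_1(\infty))\|$. Finally, subtract from $h_1$ a trace-free Lie derivative of the metric which has the value $h_1(\infty)$ at $\infty$, chosen from a fixed finite-dimensional space. This does not change $Dh_1$, and yields \eqref{solve}.
\end{proof}

\begin{lem}\label{apriori}
For large $n$, every $F_n$-invariant $\psi$ on $(N_{n,p},g_\ve)$ satisfies
$$\|\psi\|_{\mathcal Z}\le C\Big(\|\rho^\beta D^*\psi\|+\sum_j|(\psi,f_j)|\Big).$$
\end{lem}

\begin{proof}
Since $D^*$ has injective symbol, local elliptic estimates at scale $\rho$ give
\begin{equation}\label{local}
\|\psi\|_{\mathcal Z}\le C\big(\|\rho^\beta D^*\psi\|+\|\rho^{\beta-2}\psi\|\big).
\end{equation}
Choose a partition of unity $\zeta_1+\zeta_2+\zeta_3=1$ by functions of $\log\rho$, supported respectively in
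$$\rho\le R^2\sqrt a,\qquad R\sqrt a\le\rho\le R^{-1},\qquad \rho\ge R^{-2},$$
with $\rho^j|\nabla^j\zeta_i|\le C/\log R$ for $j=1,2$.

The estimates of Lemma \ref{models} are scale-invariant. By \eqref{close} and \eqref{local}, they apply to $\zeta_1\psi$ and to $\zeta_2\psi$, the latter viewed on $\RR\times(\RR^3/L_n)$. Thus $\|\zeta_i\psi\|_{\mathcal Z}\le C\|\rho^\beta D^*(\zeta_i\psi)\|$ for $i=1,2$, once $R$ and then $n$ are large. We apply \eqref{local} to $\zeta_3\psi$. The commutators contribute at most $C\|\psi\|_{\mathcal Z}/\log R$, and are absorbed. For a fixed large $R$ we obtain
\begin{equation}\label{compact}
\|\psi\|_{\mathcal Z}\le C\|\rho^\beta D^*\psi\|+C\|\psi\|_{L^2(\rho\ge R^{-2})}.
\end{equation}

If the lemma were false, there would be $n\to\infty$, $p_n\to p$ and $\psi_n$ with $\|\psi_n\|_{\mathcal Z}=1$, for which the right-hand side in the lemma tends to $0$. Note that $\xi(p)=0$, and that $g_\ve\to g_p$ smoothly on compact subsets of $N-\Sigma$. By Rellich's theorem, a subsequence of $\psi_n$ converges in $L^2_{\rm loc}(N-\Sigma)$, and by \eqref{compact} the limit $\psi$ is non-zero. It solves $D^*\psi=0$ and is orthogonal to the $f_j$. It is $\TT$-invariant, because the groups $F_n$ become dense in $\TT$. This contradicts Lemma \ref{coker}.
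\end{proof}

By Lemma \ref{apriori} and the Lax--Milgram theorem, for each $f\in\mathcal Y$ there is a unique invariant $\psi$ with
$$D(\rho^{2\beta}D^*\psi)+\sum_j(\psi,f_j)f_j=f,$$
and $\|\psi\|_{\mathcal Z}\le C\|f\|_{\mathcal Y}$. This equation is elliptic. Put $h=\rho^{2\beta}D^*\psi$ and $\eta_j=-(\psi,f_j)$. Local estimates at scale $\rho$ then show that
\begin{equation}\label{inverse}
Dh-\sum_j\eta_jf_j=f,\qquad \|h\|_{\mathcal X}+|\eta|\le C\|f\|_{\mathcal Y}.
\end{equation}
This right inverse is linear, and depends continuously on $p$.

\subsection{The Non-Linear Problem}

A ball of radius $c\rho$ has at least $c'\max(\rho,\ve)^{-3}$ disjoint translates under $F_n$. Hence the scale-invariant $H^5$ norm of $h$ on such a ball is at most $Cw\|h\|_{\mathcal X}$, where
$$w=\rho^{-2/5}\max(\rho,\ve)^{3/2}.$$
Since $\rho\ge c\ve^{3/2}$, the function $w$ is uniformly bounded. The Sobolev embedding theorem gives
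\begin{equation}\label{sup}
\rho^j|\nabla^jh|\le Cw\|h\|_{\mathcal X}\qquad(j\le2).
\end{equation}
Write $W_+(g_\ve e^h)=W_+(g_\ve)+Dh+Q(h)$. As $H^3$ is an algebra in dimension $4$, we also obtain, for $h$ and $\tilde h$ small in $\mathcal X$,
$$\|Q(h)-Q(\tilde h)\|_{\mathcal Y}\le C(\|h\|_{\mathcal X}+\|\tilde h\|_{\mathcal X})\|h-\tilde h\|_{\mathcal X}.$$

There are $O(\ve^{-3})$ blown-up points, so Lemma \ref{error} gives
\begin{align*}
\|W_+(g_\ve)-W_+(g_p)\|_{\mathcal Y}^2&\le C\ve^5\int_{c\sqrt a}^\ve\rho^{-1-2\beta}d\rho+C\ve^8\int_\ve^1\rho^{-4-2\beta}d\rho\\
&\le C\ve^{5-3\beta}=C\ve^{1/5}.
\end{align*}
Together with \eqref{fj}, this shows that $\|W_+(g_\ve)-\sum\xi_jf_j\|_{\mathcal Y}\le C\ve^{1/10}$. The contraction mapping theorem, applied with the right inverse \eqref{inverse}, now yields $(h,\eta)$, continuous in $p$, such that
\begin{equation}\label{solution}
W_+(g_\ve e^h)=\sum_j(\xi_j+\eta_j)f_j,\qquad\|h\|_{\mathcal X}+|\eta|\le C\ve^{1/10}.
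\end{equation}
Since $h=\rho^{2\beta}D^*\psi$ is small, \eqref{solution} is a quasi-linear elliptic equation for $\psi\in H^7\subset C^{4,1/2}$. So $h$ is smooth. Setting $\hat g_{n,p}=g_\ve e^h$ and $\eta_n(p)=\eta$ proves part (a) of Proposition \ref{gluing}.

The construction involves no choices other than $\ell_\pm$, $\rho$ and the cut-offs, and is unchanged if $\alpha$ is replaced by $-\alpha$. If these choices, the data $p$ and the lattice $L_n$ are invariant under a finite group of orientation-preserving symmetries, then so are $\hat g_{n,p}$ and $\eta_n(p)$.

\subsection{The Yamabe Operator}

Let $p_n\to p$ as in part (b), and let $\hat s$ be the scalar curvature of $\hat g_{n,p_n}$. By \eqref{sup}, these metrics converge to $g_p$ in $C^2$ on compact subsets of $N-\Sigma$.

\begin{lem}\label{form}
For all functions $u$ on $N_{n,p_n}$ and all $\delta>0$,
$$\int|\hat s-s_{p_n}|\,u^2\le C\ve^{1/10}\|u\|_{H^1}^2,\qquad\int_{\rho\le\delta}u^2\le C\delta^{9/10}\|u\|^2_{H^1}.$$
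\end{lem}

\begin{proof}
Since $(\ve/\rho)^4\le C\ve^{1/10}w\rho^{-2}$, Lemma \ref{error} and \eqref{sup} give $|\hat s-s_{p_n}|\le C\ve^{1/10}w\rho^{-2}$. Also $w\rho^{-2}\ge\rho^{-9/10}$. It therefore suffices to show that
$$\int w\rho^{-2}u^2\le C\|u\|_{H^1}^2 .$$

In each core $r\le\sqrt a$, replace $u$ by an extension to the Euclidean ball of its values on the annulus $\sqrt a\le r\le2\sqrt a$. Using a fixed extension operator, rescaled, which preserves constants, we obtain a function $\tilde u$ on $N$ with $\|\tilde u\|_{H^1}\le C\|u\|_{H^1}$. The $L^2$ norms of $\tilde u$ on the slices $z=\text{const}$ are bounded by $C\|\tilde u\|_{H^1}$. Hence, near $\Sigma$,
\begin{equation}\label{trace}
\int|z|^{-9/10}\tilde u^2\le C\|u\|_{H^1}^2 .
\end{equation}
This controls the region $r\ge c\ve$, where $w\rho^{-2}\le C|z|^{-9/10}$.

On a blown-up ball $r\le c\ve$, let $\bar u$ be the mean of $u$ over the annulus $\mathcal A=\{c\ve/2\le r\le c\ve\}$. Hardy's inequality, together with Poincar\'e's inequality on the core, gives $\int\rho^{-2}(u-\bar u)^2\le C\int|du|^2$. Moreover, $\int w\rho^{-2}\le C\ve^{4-9/10}$ on this ball. Its contribution is thus at most $C\int|du|^2+C\int_{\mathcal A}|z|^{-9/10}u^2$. We sum over the balls and use \eqref{trace}.
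\end{proof}

Testing with pull-backs of smooth functions on $N$, and using Lemma \ref{form}, we find that $\limsup\lambda(\hat g_{n,p_n})\le\lambda(p)$. Now let $u_n$ be the ground states, with $\|u_n\|=1$. By Lemma \ref{form} they are bounded in $H^1$. A subsequence of the $\tilde u_n$ therefore converges weakly to some $u\in H^1(N)$. The same lemma shows that $\|u\|=1$ and that $\int\hat s\,u_n^2\to\int s_pu^2$. By lower semi-continuity of the Dirichlet integral on compact subsets of $N-\Sigma$, we get $\liminf\lambda(\hat g_{n,p_n})\ge\lambda(p)$. This completes the proof of Proposition \ref{gluing}.

\section{Scalar-Flat Metrics}\label{flat}

Let $\mathbf e_1,\mathbf e_2,\mathbf e_3$ be the standard basis of $\ZZ^3$. Ground states are invariant under isometries, so if $\lambda(\hat g_{n,p})=0$, the scalar-flat conformal metric descends to $N_{n,p}/F_n$.

\subsection{The Blown-Up Hopf Manifold}

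\begin{prop}\label{hopf}
The manifold $(S^1\times S^3)\#\CPb$ admits an SFASD metric.
\end{prop}

\begin{proof}
Let $A=\operatorname{diag}(2,1,-1)$, and consider the data given by
$$G(t)=I+tA-2\max(t,0)\,\alpha^2,\qquad\alpha=\sqrt\kappa\,(\cos\theta\,dx_1+\sin\theta\,dx_3).$$
Suppose that $\kappa>0$ and $0<\theta<\pi/2$. Then the $(x_1,x_3)$-block of $A-2\alpha^2$ is not diagonal, and its lower eigenvalue is at most $-1$. So the data are admissible, $e_-$ is a multiple of $\mathbf e_1$, and $e_+$ is not.

The data with $\kappa=2$ and $\theta=0$ are also admissible. For them $P=(1-2|t|)(1-t^2)$ on $[-\frac12,\frac12]$, and $u=1$ gives the value $-\frac34$ in \eqref{lamp}. We may thus fix a small $\theta>0$ such that $\lambda<0$ at $\kappa=2$.

At $\kappa=0$ there is no crease, and $(1+t)^{-1}g$ has scalar curvature $3$ by the proof of Lemma \ref{solid}. So \eqref{lamp} is positive there, and $\lambda>0$ for some small $\kappa_0>0$.

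The closing vectors are linearly independent for all $\kappa\in[\kappa_0,2]$. After applying a continuous path in $GL(3,\RR)$, we therefore obtain data $p(\kappa,\xi)$ with
$$e_-=\mathbf e_1+\xi_-,\qquad e_+=\mathbf e_2+\xi_+,$$
for all $\kappa\in[\kappa_0,2]$ and all small $\xi\in\RR^6$. Take $v_-=\mathbf e_1$, $v_+=\mathbf e_2$ and
$$L_n=\ZZ^3+\ZZ\gamma,\qquad\gamma=(n^{-1},n^{-2},n^{-3}).$$
The lattice $nL_n$ has the basis $(1,n^{-1},n^{-2})$, $(0,1,n^{-1})$, $(0,0,1)$, and so converges to $\ZZ^3$. Moreover, $\{\mathbf e_1,\mathbf e_2,\gamma\}$ is a basis of $L_n$, so $N/F_n\approx S^1\times S^3$.

Consider the continuous map
$$(\kappa,\xi)\longmapsto\big(\lambda(\hat g_{n,p}),\ \xi+\eta_n(p)\big)\in\RR^7,\qquad p=p(\kappa,\xi),$$
on the box $[\kappa_0,2]\times[-\ve^{1/20},\ve^{1/20}]^6$. By Proposition \ref{gluing}, for large $n$ each component has opposite signs on the corresponding pair of faces. The Poincar\'e--Miranda theorem provides a zero, and there $\hat g_{n,p}$ is ASD and conformal to a scalar-flat metric.
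\end{proof}

\subsection{Elliptic Ruled Surfaces}

\begin{prop}\label{elliptic}
The one-point blow-ups of sphere bundles over the torus and over the Klein bottle admit SFASD metrics.
\end{prop}

\begin{proof}
The two sphere bundles over a given surface are related by an elementary transformation in one fiber, so they become diffeomorphic after one blow-up. It is thus enough to give one example over each base.

Let $p_0$ be given by $G(t)=I-4\pi|t|\,dx_1^2$. Both closing vectors are $\mathbf e_1$, and each half of $N$ is a flat $D^2\times T^2$. Take $v_\pm=\mathbf e_1$, $\ell_\pm=x_1$ and
$$L_n=L_n'\oplus\ZZ\,(0,0,n^{-1}),\qquad L_n'=\ZZ\,(n^{-1},n^{-2},0)\oplus\ZZ\,(0,n^{-1},0).$$
All of this is invariant under the involutions
$$\sigma(t,x)=(-t,-x),\qquad\iota(t,x_1,x_2,x_3)=(t,-x_1,-x_2,x_3).$$
The vectors in $\RR^6$ invariant under both are those with $\xi_-=\xi_+\in\RR\mathbf e_1+\RR\mathbf e_2$. For each small $\xi$ in this plane, pushing $p_0$ forward by $I+\xi_-\otimes x_1$ gives invariant data $p$ with $\xi(p)=\xi$. Then $\eta_n(p)$ lies in the same plane. Brouwer's theorem therefore gives $p_n\to p_0$ with $\xi(p_n)+\eta_n(p_n)=0$.

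We obtain ASD metrics $\hat g$, invariant under $\sigma$ and $\iota$, on $X=N_{n,p_n}/F_n$. This is a sphere bundle over $T^2$, blown up once. Since $b_+(X)=1$, formula \eqref{weitz} shows that $\lambda(\hat g)\le0$. We claim that $\lambda(\hat g)=0$ for large $n$.

\smallskip
\emph{An index.} Let $\Sp_+^j$ be the $j$-th symmetric power of the positive spin bundle, and consider the twisted Dirac operator
$$\mathcal D:\Gamma(\Sp_+\otimes\Sp_+^3)\to\Gamma(\Sp_-\otimes\Sp_+^3).$$
No spin structure is needed to define it. We show that its index on $\sigma$-invariant sections is $2$. By deformation invariance, we may compute this at $p_0$, using any $\sigma$-invariant metric.

The complex coordinates $w_1=z+ix_1$ and $w_2=x_2+ix_3$ identify $N/F_n$ with $X_0=\mathbb P(\mathcal O\oplus\mathcal L)$, where $\mathcal L$ is a flat line bundle over an elliptic curve. The involution $\sigma$ is holomorphic, and $X$ is the blow-up of $X_0$ at a fixed point. For an invariant K\"ahler metric, $\mathcal D$ is the Dolbeault operator twisted by $K^{-1}\oplus\mathcal O\oplus K\oplus K^2$. Write $\chi^\sigma$ for the Euler characteristic of the invariant part of cohomology. By Serre duality, the index is
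$$2\chi^\sigma(X,\mathcal O)+2\chi^\sigma(X,K^{-1}).$$

The first Euler characteristic is $1$, since $\sigma$ acts by $-1$ on $H^1(\mathcal O)=\CC\,d\bar w_2$, and $H^2(\mathcal O)=0$. On $X_0$, the direct image of $K^{-1}$ on the base is $\mathcal L\oplus\mathcal O\oplus\mathcal L^{-1}$, and the higher direct image vanishes. The outer summands have Euler characteristic $0$ and are interchanged by $\sigma$. The middle summand is generated by the invariant section $\partial_{w_1}\wedge\partial_{w_2}$. So $\chi^\sigma(X_0,K^{-1})=1$. Blowing up subtracts the fiber of $K^{-1}$ at the fixed point, on which $\sigma$ acts trivially. Hence $\chi^\sigma(X,K^{-1})=0$, and the index is $2$.

\smallskip
\emph{Vanishing of $\lambda$.} We have $\Sp_+\otimes\Sp_+^3=\Sp_+^2\oplus\Sp_+^4$. For an ASD metric, the Weitzenb\"ock formula reads (compare \cite{hit80})
$$\mathcal D^*\mathcal D=\Big(\nabla^*\nabla-\frac s6\Big)\oplus\Big(\nabla^*\nabla+\frac s2\Big).$$
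Suppose that $\lambda(\hat g)<0$ for infinitely many $n$. In an invariant conformal metric with $s<0$, the kernel of $\mathcal D$ then consists of sections of $\Sp_+^4=\odot^2_0\Lambda^+\otimes\CC$. On such sections, $\mathcal D\Phi=0$ is the conformally invariant equation $\nabla\cdot\Phi=0$.

So on $(N_{n,p_n},\hat g)$ there are two $L^2$-orthonormal solutions of $\nabla^*\nabla\Phi+\frac{\hat s}2\Phi=0$, invariant under $F_n$ and $\sigma$. Since $s_{p_n}\to0$ uniformly, Lemma \ref{form}, applied to $|\Phi|$, shows that $\|\nabla\Phi\|\to0$. It also shows that no $L^2$ mass is lost at $\Sigma$. In the limit we obtain two orthonormal parallel sections on $N-\Sigma$, invariant under $\TT$ and $\sigma$.

By $\sigma$-invariance, they remain linearly independent on one half $D^2\times T^2$. Their values at a point over the center of $D^2$ are fixed by the rotations of the disk. But the fixed subspace of $\Sp_+^4$ is one-dimensional. This contradiction proves the claim, and settles the case of the torus.

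\smallskip
\emph{The Klein bottle.} The scalar-flat metric on $X$ is $\iota$-invariant. Lift it to the double cover defined by the lattice $L_n'\oplus\ZZ\,(0,0,2/n)$. On this cover, the composite of $\iota$ with translation by $(0,0,1/n)$ is an orientation-preserving isometric involution. It covers the free involution $(x_2,x_3)\mapsto(-x_2,x_3+1/n)$ of the base, and interchanges the two exceptional curves. The quotient is a sphere bundle over the Klein bottle, blown up once.
\end{proof}

\subsection{The Hyperbolic Ansatz}

The remaining cases come from known constructions. We recall the one due to LeBrun \cite{L91a,L91b} and Kim \cite{kim}. Let $(Y,h)$ be an orientable convex cocompact hyperbolic $3$-manifold with non-empty conformal boundary and $H_2(Y;\RR)=0$. Let $U$ be $1$ plus the sum of the Green's functions of $k\ge0$ points, normalized to have flux $2\pi$. The homological hypothesis ensures that $\star dU$ is the curvature of a connection $\vartheta$ on a circle bundle over the complement of these points. The metric
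$$g=Uh+U^{-1}\vartheta^2$$
is ASD. It compactifies conformally, by adding the $k$ points and the boundary of $Y$ as fixed points of the circle action. Each of the $k$ points contributes a connected summand $\CPb$.

On functions pulled back from $Y$, the operator $6\Delta+s$ of $g$ is $6U^{-1}(\Delta_h-1)$. Suppose that the limit set has Hausdorff dimension $1$. Integrating the Poisson kernel against the Patterson--Sullivan measure \cite{sul} then gives a positive solution of $\Delta_hu=u$ on $Y$. Near the boundary, $u$ is the half-space height function times a smooth positive even function. Hence $u^2g$ is a smooth SFASD metric on the compactification.

For each $m\ge2$, there is a Schottky group of rank $m$ in $PSL(2,\CC)$ whose limit set has dimension $1$, by \cite[Lemma 2.1 and \S3.4]{LM}. The corresponding handlebody $Y$ gives SFASD metrics on $H_{m,k}$ for all $k\ge0$.

If $S$ is a non-orientable hyperbolic surface, take $Y$ to be the orientable line bundle over $S$ with totally geodesic zero section. Its limit set is a circle. This gives SFASD metrics on $E\#k\CPb$, with $E$ a sphere bundle over $S$, for all $k\ge1$.

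\subsection{Proof of Theorem \ref{B}}

The manifolds $H_{0,k}$, $k\ge5$, are treated in \cite{LM}. For $k\ge1$, the manifold $H_{1,k}$ is a $k$-fold cover of $H_{1,1}$, so Proposition \ref{hopf} applies. The cases $m\ge2$ have just been discussed.

It remains to consider $E\#k\CPb$. When $k\ge1$, its diffeomorphism type depends only on $S$ and $k$.

If $S=S^2$, the manifold is $\CP_2\#(k+1)\CPb$ with $k\ge9$, which is covered by \cite{RS}. If $\chi(S)=0$, then $k\ge1$, and we pull back the metrics of Proposition \ref{elliptic} by a $k$-fold self-covering of $S$.

Suppose finally that $\chi(S)<0$. Both sphere bundles over $S$ are associated with flat $O(3)$-bundles. They are therefore quotients of the product of the hyperbolic plane and the unit sphere, which is conformally flat and scalar-flat. This settles $k=0$. For $k\ge1$, the non-orientable case was treated above.

If $S$ is orientable, choose a flat bundle whose holonomy is dense in $SO(3)$. Then $E$ is a scalar-flat K\"ahler surface with $c_1\neq0$ and with no non-zero holomorphic vector fields. By \cite[Corollary 1.1]{AP}, the blow-up of such a surface at any finite set of points is again scalar-flat K\"ahler. This completes the proof of Theorem \ref{B}.

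\end{document}
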